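\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sets}{\mathcal{S}}
\newcommand{\cov}{\mathrm{cov}}

\title{Tight approximation bounds for multilevel facility-location problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the approximability of metric multilevel uncapacitated facility location. Aardal, Chudak and Shmoys gave a $3$-approximation algorithm for any number of levels in 1999, while the best lower bound, due to Krishnaswamy and Sviridenko, was $1.61$. We first prove that the factor $3$ is optimal unless $\mathrm{P}=\mathrm{NP}$: for every fixed $k\ge 275$, the $k$-level problem is NP-hard to approximate within $3-13k^{-1/3}$. The factor $3$ on the connection cost cannot be improved even if an arbitrarily large constant factor is allowed on the opening cost. The same construction shows that the integrality gap of the standard LP-relaxation tends to $3$.

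We then turn to the variant in which clients may be rejected for a submodular penalty. Using a primal-only analysis and a random scaling parameter, in the manner of Byrka, Ghodsi and Srinivasan, we obtain a $3$-approximation algorithm. This improves on the ratio $3.314$, and it is optimal by our first result.
\end{abstract}

\section{Introduction}

In many distribution systems a client is served by a sequence of facilities of different types, such as a shop, a warehouse and a factory. Multilevel facility location asks where to place the facilities of all types at once. We show that the best possible approximation ratio for the metric version of this problem is $3$, both with and without penalties for unserved clients.

An instance of the \emph{$k$-level uncapacitated facility location problem} ($k$-level UFL) consists of a set $\C$ of clients, disjoint sets $\F_1,\dots,\F_k$ of facilities with union $\F$, an opening cost $f_i\ge0$ for each $i\in\F$, and a metric $c$ on $\C\cup\F$. A \emph{path} is a tuple $p=(i_1,\dots,i_k)\in\F_1\times\dots\times\F_k$, and its length for client $j$ is
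\[
c_{jp}=c_{ji_1}+c_{i_1i_2}+\dots+c_{i_{k-1}i_k}.
\]
A solution opens some facilities and assigns to each client a path of open facilities. It pays the opening costs and, for each client, the length of the assigned path. In \emph{multilevel UFL} the number $k$ is part of the input.

The case $k=1$ is the classical UFL problem. Guha and Khuller~\cite{GK} proved a lower bound of $1.463\ldots$ on its approximation ratio. A long line of algorithms, including \cite{STA,CS,Svi,Li}, approached this value, and it has recently been attained~\cite{OAI,HMM}. For more levels a wide gap has remained. Shmoys, Tardos and Aardal~\cite{STA} gave a constant ratio for $k=2$, and Aardal, Chudak and Shmoys~\cite{ACS} obtained the ratio $3$ for all $k$ by LP-rounding. Later improvements apply to a bounded number of levels. After the work of Ageev, Ye and Zhang~\cite{AYZ}, Zhang~\cite{Zhang} reached $1.77$ for $k=2$. Byrka and Rybicki~\cite{BR} rounded a stronger LP and obtained a ratio below $3$ for each fixed $k$. Byrka, Li and Rybicki~\cite{BLR} lowered these ratios, for instance to $1.97$ for $k=3$ and $2.47$ for $k=10$, but they still converge to $3$. The strongest hardness results known to us are those of Krishnaswamy and Sviridenko~\cite{KS}: $1.539$ for $k=2$, and $1.61$ for general $k$.

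Our main result closes the gap between $1.61$ and $3$. We prove that for every fixed $k\ge275$ it is NP-hard to approximate $k$-level UFL within $3-13k^{-1/3}$, even in the shortest-path metric of an unweighted graph. Hence the algorithm of~\cite{ACS} has the best possible constant ratio for multilevel UFL, unless $\mathrm{P}=\mathrm{NP}$. The same lower bound holds, unconditionally, for the integrality gaps of the relaxations used in~\cite{ACS} and~\cite{BR}.

Our lower bound has a parallel in the treatment of UFL by Byrka, Ghodsi and Srinivasan~\cite{BGS}. They scale a fractional solution by a parameter $\gamma$ and compare each client only with its own part of that solution. The client misses all of its facilities with probability at most $e^{-\gamma}$, and then takes a detour of three hops. This yields the trade-off $(\gamma,1+2e^{-\gamma})$ between opening and connection cost for a range of $\gamma$, matching the lower bound of Jain, Mahdian and Saberi~\cite{JMS}. A similar accounting appears in our reduction, over many levels. On a single level, a large $\gamma$ makes misses rare. We arrange the levels in a tree so that misses accumulate: for any constant $\gamma$, even the best direct path of a typical client has a closed facility on almost every level. Each such level then costs three hops instead of one. The remaining difficulty is that a client is adjacent to many leaves, so clients create shortcuts in the tree. We make these shortcuts useless by letting the tree branch, at regular intervals, on a part of the client's identity.

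Two ingredients of the reduction have clear precedents. Krishnaswamy and Sviridenko~\cite{KS} already used one maximum-coverage instance per level. The way misses accumulate in a tree underlies the lower bounds for the group Steiner tree problem of Halperin et al.~\cite{HKKSW} and of Halperin and Krauthgamer~\cite{HK}. Those bounds exclude paths that are entirely open, whereas we must also exclude paths that are open on any constant fraction of the levels.

Next we consider multilevel UFL with submodular penalties, where any set $T$ of clients may be rejected at a cost $h(T)$. The best ratios we know of for general $k$ are due to Li, Xu, Du and Wu~\cite{LXDW}: $3$ for linear $h$, and $1+2/(1-e^{-2})<3.314$ for submodular $h$. Here we use the method of~\cite{BGS} directly. We bound each client's cost by primal quantities alone and, as proposed there, draw $\gamma$ at random. (Random scaling also appears in \cite{STA,Svi,Li,BLR}.) A suitable density gives the ratio $3$ for submodular penalties, which is again optimal.

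\section{Multilevel facility location problem}
\label{sec:hard}

We first outline the reduction and then define its parts.

\begin{enumerate}
\item Take a set system on a universe $U$ that is hard for maximum coverage.
\item Build a tree of depth $k$ in which every step down chooses a set. Its non-root nodes are the facilities, and the clients are the $k$-tuples of elements of $U$.
\item Divide the depths into blocks of length $H$. After each block, let the tree also branch on the client coordinates that belong to this block.
\item Join each client to the leaves consistent with it, and take the shortest-path metric.
\item Make the opening cost of each facility proportional to the number of clients consistent with it.
\end{enumerate}

\paragraph{Set systems.}
For a positive integer $K$, a \emph{$K$-system} is a finite set $U$ with a family $\Sets$ of subsets, each of size $|U|/K$, whose union is $U$. Repeated sets count as different members of $\Sets$. For $\G\subseteq\Sets$, let $\cov(\G)$ be the fraction of $U$ covered by $\G$. Define
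\[
\varphi(\beta)=\frac{2\beta}{2+\beta}\qquad(\beta\ge0).
\]
This function is increasing and concave. It satisfies $\varphi(\beta)\ge1-e^{-\beta}$, since $\ln\frac{2+\beta}{2-\beta}\ge\beta$ for $0\le\beta<2$. We call a $K$-system
\begin{itemize}
\item \emph{perfect} if some $K$ of its sets partition $U$, and
\item \emph{$\delta$-lossy} if $\cov(\G)\le\varphi(|\G|/K)+\delta$ for every $\G\subseteq\Sets$.
\end{itemize}
The following is a form of Feige's theorem on maximum coverage~\cite{Feige}. As we need it for subfamilies of all sizes, we derive it from Label Cover in Appendix~\ref{app:cover}.

\begin{lemma}\label{lem:cover}
For every fixed $\delta\in(0,1/3)$ it is NP-hard, given $K$ and a $K$-system, to distinguish whether the system is perfect or $\delta$-lossy.
\end{lemma}

\paragraph{Parameters.}
Fix $k\ge275$ and let $\kappa=k^{1/3}$, so that $\kappa>6.5$. Set
\[
H=\lceil2\kappa^2\rceil,\qquad \delta=\frac1{20H\kappa},
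\]
and fix a rational number $\lambda\in[1.1/\kappa,\,1.2/\kappa]$. The depths $1,\dots,k$ are divided into $L=\lceil k/H\rceil$ \emph{blocks} of $H$ consecutive depths; the last block may be shorter. For $1\le t\le k$, let $r(t)=H\lfloor(t-1)/H\rfloor$ be the number of depths before the block of $t$, and let $r(0)=0$. Note that $r(t)\le t\le r(t)+H$.

\paragraph{The tree.}
Let $(U,\Sets)$ be a $K$-system. The clients are the tuples $j=(j_1,\dots,j_k)\in U^k$, and $n=|U|^k$ is their number. For $0\le t\le k$, a \emph{node of depth $t$} is a tuple
\[
v=(S_1,\dots,S_t;\ u_1,\dots,u_{r(t)}),
\qquad S_1,\dots,S_t\in\Sets,\quad u_s\in S_s\ \text{ for } s\le r(t).
\]
For $t\ge1$, the parent of $v$ is $(S_1,\dots,S_{t-1};u_1,\dots,u_{r(t-1)})$. This defines a tree whose root is the empty tuple and whose leaves have depth $k$. Every node counts as its own ancestor and descendant. We say that $v$ \emph{contains} the clients in
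\[
D(v)=\{u_1\}\times\dots\times\{u_{r(t)}\}\times S_{r(t)+1}\times\dots\times S_t\times U^{k-t}.
\]
A client contained in $v$ is contained in all ancestors of $v$. The \emph{mass} of $v$ is $\mu(v)=|D(v)|/n>0$.

\paragraph{Distances and costs.}
Add the clients to the tree as new vertices, and join each client to every leaf that contains it. The resulting graph is connected because $\Sets$ covers $U$. Let $c$ be its shortest-path metric, with all edges of length $1$. We assign depth $k+1$ to the clients, so every edge joins two consecutive depths.

For $1\le l\le k$, the level $\F_l$ is the set of nodes of depth $k+1-l$. The root is not a facility. The opening cost of $v$ is $f_v=\lambda|D(v)|=\lambda n\mu(v)$. Since $k$ is fixed, the instance can be built in polynomial time.

\subsection{Analysis}

\begin{lemma}\label{lem:yes}
If the system is perfect, there is a solution with opening cost $\lambda kn$ and connection cost $kn$.
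\end{lemma}

\begin{proof}
Fix $K$ sets that partition $U$, and open the facilities all of whose sets $S_s$ are among them. Each client is contained in exactly one open node of each depth $1,\dots,k$. Hence the opening cost is $\lambda n$ per level. These $k$ nodes form a path in the tree, starting at a leaf adjacent to the client, so the client pays $k$.
\end{proof}

This solution opens mass $1$ on each level. The mass that another solution opens on a level can thus be read as its scaling parameter $\gamma$ on that level.

Now fix an arbitrary solution. A \emph{chain for client $j$} is a set of open nodes that all contain $j$ and lie on a common root-to-leaf path. Their depths need not be consecutive. Let $Z_j$ be the largest size of a chain for $j$. We first show that, up to the length of one block, $j$ pays three hops for every level outside its longest chain.

\begin{lemma}\label{lem:route}
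The connection cost of client $j$ is at least $3k-2H-2Z_j$.
\end{lemma}

\begin{proof}
Let $p$ be the path assigned to $j$, and let $a_s$ be its facility of depth $s$. Concatenating shortest paths gives a walk $W$ of length $c_{jp}+1$ that starts at the root, makes stops at $a_1,a_2,\dots,a_k$ in this order, and ends at $j$. Let $j'$ be the first client on $W$; possibly $j'=j$. Cut $W$ at this point into a walk $W_1$ from the root to $j'$ and a walk $W_2$ from $j'$ to $j$. Let $t$ be the number of stops made in $W_1$.

Let $w$ be the leaf from which $W_1$ enters $j'$. Let $g\ge0$ be the largest depth of an ancestor of $w$ that contains $j$, and put $m=\min\{t,g\}$.

Without its last edge, $W_1$ is a walk in the tree from the root to $w$. It uses each of the $k$ edges of the root-to-$w$ path. Those of $a_1,\dots,a_m$ that lie on this path have depth at most $g$, so they form a chain for $j$. Hence at least $m-Z_j$ of these nodes lie off the path. The subtree of such a node includes neither the root nor $w$, so $W_1$ crosses the edge between the node and its parent at least twice. These edges are distinct and are not on the root-to-$w$ path. Therefore
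\begin{equation}\label{eq:w1}
|W_1|\ge k+1+2(m-Z_j).
\end{equation}
We claim that
\begin{equation}\label{eq:w2}
|W_2|\ge2(k-m-H).
\end{equation}

\noindent\textbf{Case 1.} $t\le g$, so $m=t$. If $t=k$, there is nothing to prove. Otherwise $W_2$ goes from depth $k+1$ to $a_{t+1}$ and back to depth $k+1$, which takes at least $2(k-t)$ edges.

\smallskip\noindent\textbf{Case 2.} $g<t$, so $m=g<k$. The ancestor of $w$ of depth $g+1$ contains $j'$ but not $j$. Hence $j_s\ne j'_s$ for some $s\le g+1$. Say that a node of depth $d$ \emph{records} coordinate $s$ if $r(d)\ge s$, the recorded value being $u_s$. Each client records its own $s$-th coordinate. Two adjacent vertices that both record coordinate $s$ record the same value. The ends of $W_2$ record different values, so $W_2$ visits a node that does not record coordinate $s$. Its depth $d$ satisfies $d\le r(d)+H\le s-1+H\le g+H$. Thus $|W_2|\ge2(k+1-g-H)$.

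\smallskip
This proves (\ref{eq:w2}). Adding (\ref{eq:w1}) gives $c_{jp}+1\ge3k+1-2H-2Z_j$.
\end{proof}

Next we show that chains are short when the system is lossy. If a block has open mass $\gamma$ on each of its $H$ levels, an average client is contained in $\gamma H$ of its open nodes. Nevertheless, the longest chain among them has average size only about $\sqrt{\gamma H}$. The recursion in the proof is the one familiar from the extinction of critical branching processes.

\begin{lemma}\label{lem:chain}
Suppose that the system is $\delta$-lossy. Let $B$ be the set of open nodes of one block, let $M=\sum_{v\in B}\mu(v)$, and let $Z_j^B$ be the largest size of a chain for $j$ inside $B$. Then, for a uniformly random client $j$,
\[
E[Z_j^B]\le2\sqrt{2M}+\delta HM.
\]
\end{lemma}

\begin{proof}
The \emph{rank} of $v\in B$ is the number of its ancestors in $B$, including $v$. Nodes outside $B$ have no rank. Fix an integer $R\ge1$. We will show that
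\begin{equation}\label{eq:tail}
\Pr[Z_j^B\ge R]\le\frac{2M}{R^2}+\delta M.
\end{equation}
We may assume that some node has rank $R$, since otherwise the probability is $0$. For any node $v$ of the block, open or not, let $Q(v)$ be the union of the sets $D(v')$ over all descendants $v'$ of $v$ of rank $R$. Let $q(v)=|Q(v)|/n$. For $1\le d\le R$ define
\[
m_d=\sum_{v\text{ of rank }d}\mu(v),\qquad
P_d=\sum_{v\text{ of rank }d}q(v).
\]
Then $m_d>0$, $\sum_dm_d\le M$ and $P_R=m_R$. If $Z_j^B\ge R$, then $j$ is contained in a node of rank $R$, and so $j\in Q(v)$ for some $v$ of rank $1$. Thus $\Pr[Z_j^B\ge R]\le P_1$.

Consider a node $v$ of rank $d<R$ and depth $t$. Let $\sigma(v)$ be the sum of $q(v')$ over its descendants $v'$ of rank $d+1$. We claim that
\begin{equation}\label{eq:node}
\frac{q(v)}{\mu(v)}\le\varphi\left(\frac{\sigma(v)}{\mu(v)}\right)+\delta.
\end{equation}
If $t$ is the last depth of the block, then $q(v)=0$. Otherwise $v$ has exactly one child $v_S$ for each $S\in\Sets$, and $Q(v)=\bigcup_SQ(v_S)$. Within the block, the client set of a descendant of $v_S$ is obtained from $D(v)$ by requiring $j_{t+1}\in S$ and possibly restricting later coordinates. Hence there is a set $Y_S$ such that
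\[
Q(v_S)=\{j\in D(v):\ j_{t+1}\in S,\ (j_{t+2},\dots,j_k)\in Y_S\}.
\]
For a uniformly random $j\in D(v)$, the coordinate $j_{t+1}$ is uniform in $U$ and independent of the (possibly empty) tuple $\omega=(j_{t+2},\dots,j_k)$. In particular, $q(v_S)=\mu(v)\Pr[\omega\in Y_S]/K$. Let $\G(\omega)=\{S\in\Sets:\omega\in Y_S\}$. We condition on $\omega$, use that the system is lossy, and apply Jensen's inequality:
\[
\frac{q(v)}{\mu(v)}=E_\omega[\cov(\G(\omega))]
\le\varphi\left(\frac{E_\omega|\G(\omega)|}{K}\right)+\delta
=\varphi\left(\frac{\sum_Sq(v_S)}{\mu(v)}\right)+\delta.
\]
Every node of rank $R$ in the subtree of $v_S$ has its ancestor of rank $d+1$ in the same subtree. The union bound therefore gives $\sum_Sq(v_S)\le\sigma(v)$, and (\ref{eq:node}) follows.

The values $\sigma(v)$ of the nodes of rank $d$ sum to $P_{d+1}$. Averaging (\ref{eq:node}) over these nodes with weights $\mu(v)/m_d$, and using concavity again, we get
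\[
P_d\le\psi_d(P_{d+1})+\delta m_d,\qquad\text{where }\ 
\psi_d(x)=m_d\,\varphi(x/m_d)=\frac{2m_dx}{2m_d+x}.
\]
Define $\bar P_R=m_R$ and $\bar P_d=\psi_d(\bar P_{d+1})$ for $d<R$. Since $0\le\psi_d'(x)\le1$ for $x\ge0$, downward induction gives $P_d\le\bar P_d+\delta(m_d+\dots+m_{R-1})$. In particular, $P_1\le\bar P_1+\delta M$. Moreover, $1/\bar P_d=1/\bar P_{d+1}+1/(2m_d)$. By the Cauchy--Schwarz inequality,
\[
\frac1{\bar P_1}\ge\sum_{d=1}^R\frac1{2m_d}\ge\frac{R^2}{2M}.
\]
This proves (\ref{eq:tail}). Finally, $Z_j^B\le H$, and so
\begin{align*}
E[Z_j^B]&\le\sum_{R=1}^H\left(\min\left\{1,\frac{2M}{R^2}\right\}+\delta M\right)\\
&\le\int_0^\infty\min\left\{1,\frac{2M}{x^2}\right\}dx+\delta HM
=2\sqrt{2M}+\delta HM.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:no}
If the system is $\delta$-lossy, every solution costs at least $(3-9.3/\kappa)\,kn$.
\end{lemma}

\begin{proof}
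Let $M_b$ be the open mass in block $b$. The opening cost is $\lambda n\sum_bM_b$, and $Z_j$ is at most the sum of the values $Z_j^B$ over the blocks. By Lemmas~\ref{lem:route} and~\ref{lem:chain}, the total cost divided by $n$ is at least
\[
3k-2H+\sum_{b=1}^L\left((\lambda-2\delta H)M_b-4\sqrt{2M_b}\right).
\]
We have $\lambda-2\delta H\ge1/\kappa$, and $4\sqrt{2M_b}\le M_b/\kappa+8\kappa$ by the AM--GM inequality. Each term of the sum is thus at least $-8\kappa$. Since $H\le2\kappa^2+1$ and $L\le\kappa/2+1$, the whole expression is at least
\[
3k-2H-8\kappa L\ \ge\ 3k-8\kappa^2-8\kappa-2\ \ge\ 3k-9.3\kappa^2,
\]
where the last step uses $\kappa>6.5$. It remains to note that $\kappa^2=k/\kappa$.
\end{proof}

\begin{theorem}\label{thm:hard}
For every fixed $k\ge275$, it is NP-hard to approximate $k$-level UFL within a factor of $3-13k^{-1/3}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:yes}, a perfect system gives an instance with optimum at most $(1+1.2/\kappa)kn$. By Lemma~\ref{lem:no}, a $\delta$-lossy system gives an instance with optimum at least $(3-9.3/\kappa)kn$. Since
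\begin{equation}\label{eq:ratio}
\left(3-\frac{13}\kappa\right)\left(1+\frac{1.2}\kappa\right)<3-\frac{9.4}\kappa<3-\frac{9.3}\kappa,
\end{equation}
an algorithm with the stated ratio would distinguish the two cases of Lemma~\ref{lem:cover}.
\end{proof}

An algorithm is an \emph{$(a,b)$-approximation} if its cost is at most $aF_{OPT}+bC_{OPT}$, where $F_{OPT}$ and $C_{OPT}$ are the opening and connection costs of an optimal solution.

\begin{corollary}\label{cor:hard}
Unless $\mathrm{P}=\mathrm{NP}$, multilevel UFL has no polynomial-time $(3-\epsilon)$-approximation for any constant $\epsilon>0$. More generally, for all constants $a\ge1$ and $1\le b<3$, there is a $k$ for which $k$-level UFL has no polynomial-time $(a,b)$-approximation.
\end{corollary}

\begin{proof}
In our instances every client pays at least $k$. For a perfect system, Lemma~\ref{lem:yes} therefore gives $F_{OPT}\le\lambda kn$ and $C_{OPT}\le(1+\lambda)kn$. An $(a,b)$-approximation then pays at most $(b+(a+b)\lambda)kn$. For large $k$ this is below the bound of Lemma~\ref{lem:no}.
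\end{proof}

\subsection{A fixed number of levels}

Corollary~\ref{cor:hard} and the algorithm of~\cite{ACS} determine the threshold when $k$ is unrestricted. We do not determine it for any individual $k\ge2$. For large fixed $k$ it is at least $3-O(k^{-1/3})$ and, by~\cite{BR}, strictly less than $3$. Our exponent balances three relative losses: $\lambda$ for opening the cheap solution, $O(H/k)$ in Lemma~\ref{lem:route}, and $O(1/(\lambda H))$ for the chains. We do not know whether this exponent is the right one. We have not optimized the constant $13$. With it, our bound exceeds $1.61$ for all $k\ge820$, and it gives nothing new for small $k$.

\section{Multilevel facility location with submodular penalties}
\label{sec:pen}

In this section the input also includes a value oracle for a monotone submodular function $h:2^{\C}\to\mathbb{Q}_{\ge0}$ with $h(\emptyset)=0$. A solution may reject a set $T$ of clients and pay $h(T)$ instead of connecting them. The number of levels is arbitrary.

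\paragraph{Relaxation.}
Let $\hat h(z)=\int_0^1h(\{j:z_j>s\})\,ds$ be the Lov\'asz extension of $h$. We use the following program, in which $p$ ranges over all paths.
\begin{equation}\label{eq:lp}
\begin{aligned}
\text{minimize}\quad&\sum_{i\in\F}f_iy_i+\sum_{j\in\C}\sum_pc_{jp}x_{jp}+\hat h(z)\\
\text{subject to}\quad&\sum_px_{jp}+z_j=1&&\text{for all }j\in\C,\\
&\sum_{p\ni i}x_{jp}\le y_i&&\text{for all }i\in\F,\ j\in\C,\\
&0\le x_{jp},\,y_i,\,z_j\le1.
\end{aligned}
\end{equation}
With $z=0$ this is the LP of~\cite{ACS}. The variables $x_{jp}$ describe a flow of value $1-z_j$ from $j$ through the levels, with node capacities $y_i$. They can therefore be replaced by polynomially many arc variables. The function $\hat h$ is a maximum of linear functions, and the greedy algorithm finds a maximizing one~\cite{Lovasz}. Hence the ellipsoid method~\cite{GLS} and a flow decomposition give, in polynomial time, an optimal solution $(x^*,y^*,z^*)$ of polynomial support. Write
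\[
F^*=\sum_if_iy_i^*,\qquad C_j^*=\sum_pc_{jp}x^*_{jp},\qquad s_j=1-z_j^*.
\]
The rounding uses only the feasibility of this solution.

\paragraph{Scaling.}
For each client $j$, order the paths with $x^*_{jp}>0$ by non-decreasing length. For $0<\alpha\le s_j$, let $\ell_j(\alpha)$ be the length of the first path at which the accumulated flow reaches $\alpha$. Let $G_j(\alpha)=\int_0^\alpha\ell_j(u)\,du$, so that $G_j(s_j)=C_j^*$.

To scale by $\gamma=1/\alpha$, keep the first $\alpha$ units of the flow of $j$, possibly using only part of the flow on the last path, and multiply them by $\gamma$. The result is a probability distribution $\overline x_{jp}\le x^*_{jp}/\alpha$ on paths. Its support consists of the \emph{close} paths of $j$. Their average and maximum lengths are
\[
d_j^{(c)}=G_j(\alpha)/\alpha,\qquad d_j^{(max)}=\ell_j(\alpha).
\]

\paragraph{Algorithm.}
We reject clients by a random threshold, as in~\cite{GLRS,LDXX}. The clustering rule is the one used in~\cite{BGS}, and we open one path per cluster, as in~\cite{ACS}.
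\begin{enumerate}
\item Draw $\alpha\in(0,1]$ with density $\frac32\sqrt\alpha$.
\item Reject the clients with $s_j<\alpha$, and scale the flows of the others by $1/\alpha$.
\item Process the remaining clients by non-decreasing $d_j^{(c)}+d_j^{(max)}$. If a close path of $j$ shares a facility with a close path of an earlier cluster center, add $j$ to the cluster of one such center. Otherwise make $j$ the center of a new cluster.
\item For each center $j'$, draw a path $p$ with probability $\overline x_{j'p}$. Open its facilities and assign the whole cluster to $p$.
\end{enumerate}

\paragraph{Analysis.}
We first bound the cost for a fixed value of the parameter.

\begin{lemma}\label{lem:fixed}
Conditioned on $\alpha$, facility $i$ is opened with probability at most $y_i^*/\alpha$. A client $j$ that is not rejected has expected connection cost at most $2\ell_j(\alpha)+G_j(\alpha)/\alpha$.
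\end{lemma}

\begin{proof}
Facility $i$ lies on close paths of at most one center $j'$, which opens it with probability $\sum_{p\ni i}\overline x_{j'p}\le y_i^*/\alpha$.

A center $j$ pays $d_j^{(c)}$ in expectation. Any other client $j$ shares a facility $i$ with its center $j'$. By the triangle inequality along their close paths, $c_{jj'}\le c_{ji}+c_{ij'}\le d_j^{(max)}+d_{j'}^{(max)}$. Also, $c_{jp}\le c_{jj'}+c_{j'p}$ for every path $p$. The expected cost of $j$ is thus at most
\[
d_j^{(max)}+d_{j'}^{(max)}+d_{j'}^{(c)}\le2d_j^{(max)}+d_j^{(c)},
\]
because $j'$ was processed before $j$.
\end{proof}

\begin{theorem}\label{thm:pen}
The algorithm returns a solution of expected cost at most
\[
3F^*+3\sum_{j\in\C}C_j^*+\tfrac32\,\hat h(z^*).
\]
A solution of at most this cost can also be found deterministically in polynomial time.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:fixed}, the expected opening cost is at most $F^*\int_0^1\frac32\alpha^{-1/2}\,d\alpha=3F^*$. The density is chosen so that the bound on the connection cost becomes a derivative. Indeed, $G_j$ is piecewise linear with derivative $\ell_j$, so the expected connection cost of $j$ is at most
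\[
\int_0^{s_j}\frac32\sqrt\alpha\left(2\ell_j(\alpha)+\frac{G_j(\alpha)}\alpha\right)d\alpha
=3\int_0^{s_j}\bigl(\sqrt\alpha\,G_j(\alpha)\bigr)'\,d\alpha
=3\sqrt{s_j}\,C_j^*\le3C_j^*.
\]
The expected penalty is
\[
\int_0^1\frac32\sqrt\alpha\;h(\{j:z_j^*>1-\alpha\})\,d\alpha\le\frac32\,\hat h(z^*).
\]

We now remove the randomness. For fixed $\alpha$, let each center take the close path that minimizes its opening cost plus the connection cost of the cluster. By Lemma~\ref{lem:fixed}, the total cost is at most
\[
\Phi(\alpha)=\frac{F^*}\alpha+\sum_{j:\,s_j\ge\alpha}\left(2\ell_j(\alpha)+\frac{G_j(\alpha)}\alpha\right)+h(\{j:s_j<\alpha\}),
\]
and we have just bounded $E[\Phi(\alpha)]$. The accumulated flow values of all clients cut $(0,1]$ into polynomially many intervals $(a,b]$. On each of them $\Phi$ is an affine function of $1/\alpha$, and hence monotone. On the first interval it is non-increasing. The infimum over an interval is therefore either $\Phi(b)$ or the limit from the right at some $a>0$. In the latter case, run the algorithm with $\alpha=a$, rejecting also the clients with $s_j=a$. Lemma~\ref{lem:fixed} still applies. Since $\ell_j$ is non-decreasing and $G_j$ is continuous, the cost is at most that limit. The best of these polynomially many runs thus costs at most $\inf_\alpha\Phi(\alpha)\le E[\Phi(\alpha)]$.
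\end{proof}

Multilevel UFL is the special case in which $h(T)$ is a sufficiently large multiple of $|T|$. Together with Corollary~\ref{cor:hard}, this gives the following.

\begin{corollary}
Multilevel UFL with submodular penalties has a polynomial-time $3$-approximation algorithm. No smaller constant ratio is possible unless $\mathrm{P}=\mathrm{NP}$.
\end{corollary}

Appendix~\ref{app:gap} shows that the integrality gap of (\ref{eq:lp}) tends to $3$, even without penalties.

\appendix
\begin{center}
\Large\textbf{Appendix}
\end{center}

\section{Hard set systems}
\label{app:cover}

We prove Lemma~\ref{lem:cover}. The construction follows Feige~\cite{Feige}, and we claim no novelty for it.

A \emph{Label Cover} instance consists of a bipartite graph with sides $V$ and $W$, regular on each side, and a surjection $\pi_{vw}:\Sigma\to\Gamma$ for each edge $vw$. A labeling gives each $v\in V$ a label $a_v\in\Sigma$ and each $w\in W$ a label $b_w\in\Gamma$. It satisfies the edge $vw$ if $\pi_{vw}(a_v)=b_w$. We use the following standard result. It follows from the PCP theorem~\cite{AS,ALMSS} by parallel repetition~\cite{Raz} of the clause--variable game for 3SAT-5; see~\cite[Section~2]{Feige}.

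\begin{theorem}\label{thm:lc}
For every $\eta>0$ there are finite sets $\Sigma$ and $\Gamma$ for which it is NP-hard to distinguish Label Cover instances where some labeling satisfies all edges from those where every labeling satisfies at most an $\eta$ fraction of the edges.
\end{theorem}

\paragraph{Construction.}
Choose an integer $q\ge2$ such that $(1-1/q)^{\beta q}\ge e^{-\beta}-\delta/3$ for all $\beta\in[0,2]$. Put $\tau=6q/\delta$ and $\eta=\delta/(3q^2\tau^2)$, and take an instance from Theorem~\ref{thm:lc}.

The universe $U$ consists of all tuples $(w,v_1,\dots,v_q,\xi)$, where $w\in W$, each $v_i$ is a neighbor of $w$, and $\xi$ is a function from $\Gamma$ to $\{1,\dots,q\}$. For $1\le i\le q$, $v\in V$ and $a\in\Sigma$, the family $\Sets$ has the set
\[
S_{i,v,a}=\{(w,v_1,\dots,v_q,\xi)\in U:\ v_i=v,\ \xi(\pi_{vw}(a))=i\}.
\]
The system has polynomial size. In a uniformly random element of $U$, the pair $v_iw$ is a uniformly random edge, so $v_i$ is uniform in $V$. Each set therefore has size $|U|/K$, where $K=q|V|$. To cover a given element, pick any $b\in\Gamma$, let $i=\xi(b)$, and take $S_{i,v_i,a}$ with $\pi_{v_iw}(a)=b$. Hence $(U,\Sets)$ is a $K$-system.

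\paragraph{Analysis.}
Suppose that a labeling satisfies all edges. The element $(w,v_1,\dots,v_q,\xi)$ lies in $S_{i,v_i,a_{v_i}}$ for $i=\xi(b_w)$. So the $K$ sets $S_{i,v,a_v}$ cover $U$, and by their sizes they partition it. The system is perfect.

Suppose now that no labeling satisfies more than an $\eta$ fraction of the edges. Let $\G\subseteq\Sets$ and $\beta=|\G|/K$. We may assume $\beta<2$, since $\varphi(2)=1$. Define the lists $\Lambda_{i,v}=\{a:S_{i,v,a}\in\G\}$. For a uniformly random element of $U$, let $N=\sum_i|\Lambda_{i,v_i}|$. Then $E[N]=\beta q$, so $\Pr[N>\tau]\le\delta/3$ by Markov's inequality.

Say that indices $i\ne i'$ \emph{collide} if $\pi_{v_iw}(\Lambda_{i,v_i})$ and $\pi_{v_{i'}w}(\Lambda_{i',v_{i'}})$ intersect. Fix $i\ne i'$, and let $\rho$ be the probability that they collide and $N\le\tau$. Consider the following random labeling. Each $v$ takes a uniformly random label from $\Lambda_{i,v}$. Independently, each $w$ picks a uniformly random neighbor $v'$ and a uniformly random $a'\in\Lambda_{i',v'}$, and takes the label $\pi_{v'w}(a')$. An arbitrary label is used whenever a list is empty. The expected fraction of satisfied edges is at least $\rho/\tau^2$, so $\rho\le\eta\tau^2$. Summing over pairs, the probability that any two indices collide is at most $\delta/3+q^2\eta\tau^2=2\delta/3$.

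Condition on a tuple $(w,v_1,\dots,v_q)$ without collisions. The element is uncovered exactly when $\xi(b)\ne i$ for all $i$ and all $b\in\pi_{v_iw}(\Lambda_{i,v_i})$. These conditions concern at most $N$ labels $b$, and they forbid one value of $\xi(b)$ for each. They all hold with probability at least $(1-1/q)^N$. By Jensen's inequality,
\[
1-\cov(\G)\ge E\bigl[(1-1/q)^N\bigr]-\frac{2\delta}3
\ge(1-1/q)^{\beta q}-\frac{2\delta}3\ge e^{-\beta}-\delta.
\]
Thus $\cov(\G)\le\varphi(\beta)+\delta$, and the system is $\delta$-lossy. This proves Lemma~\ref{lem:cover}.

\section{Integrality gap example}
\label{app:gap}

\begin{theorem}
For every $k\ge275$, the relaxation (\ref{eq:lp}) with $z=0$ has integrality gap at least $3-13k^{-1/3}$ for $k$-level UFL.
\end{theorem}

\begin{proof}
Let $U$ consist of the $K$-element subsets of $\{1,\dots,K^2\}$, and let $S_i=\{u\in U:i\in u\}$ for $1\le i\le K^2$. This is a $K$-system in which every element lies in exactly $K$ sets. For $\beta<2$ and $K\ge4$, any $\beta K$ of the sets leave uncovered a fraction
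\[
\prod_{s=0}^{\beta K-1}\left(1-\frac K{K^2-s}\right)\ge\left(1-\frac1{K-2}\right)^{\beta K}
\]
of $U$. The right-hand side tends to $e^{-\beta}$ uniformly on $[0,2]$. So the system is $\delta$-lossy for large $K$. Build the instance of Section~\ref{sec:hard} from it. By Lemma~\ref{lem:no}, every integral solution costs at least $(3-9.3/\kappa)kn$.

Each client is contained in exactly $K^t$ nodes of depth $t$. Set $y_v=K^{-t}$ for every facility $v$ of depth $t$. For each client $j$ and each leaf containing $j$, send flow $K^{-k}$ along the tree path from that leaf to depth $1$. A node of depth $t$ that contains $j$ has $K^{k-t}$ such leaves below it, so it carries flow exactly $y_v$ from $j$. Other nodes carry none. The solution is therefore feasible. Its opening cost is $\lambda n$ per level and its connection cost is $kn$, for a total of at most $(1+1.2/\kappa)kn$. Inequality (\ref{eq:ratio}) completes the proof.
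\end{proof}

In this fractional solution each facility below the top level forwards its flow to a single facility on the next level, and that facility is opened at least as much. The solution is thus also feasible, at the same cost, for the extended LP of~\cite{BR,BLR}, which has a separate copy of each facility for every path from it to the top level. That LP has the same lower bound on its integrality gap.

\end{document}
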